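\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=22mm,right=22mm,top=22mm,bottom=24mm]{geometry}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\tr}{\operatorname{tr}}
\setlist{itemsep=1pt,topsep=2pt}

\title{\bfseries Sharp bounds for periodic foams and flat tori:\\[3pt]
\large $\sigma(\Gamma)\asymp\mu(\Gamma^*)$ and $c_2(\R^n/\Gamma)=O(\sqrt n)$
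for every lattice $\Gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
For a lattice $\Gamma\subset\R^n$, let $\sigma(\Gamma)$ be the infimum of the
ratio of surface area to volume over all sets that tile $\R^n$ by
$\Gamma$-translates, and let $c_2(\R^n/\Gamma)$ be the least distortion of an
embedding of the flat torus into Hilbert space. We prove that
$\sigma(\Gamma)$ equals the covering radius $\mu(\Gamma^*)$ of the dual
lattice up to a universal factor. This determines the order of the optimal
foam for every lattice, which Kindler, O'Donnell, Rao and Wigderson did for
rectangular lattices. We also prove $c_2(\R^n/\Gamma)=O(\sqrt n)$, improving
the $O(\sqrt{n\log n})$ of Agarwal, Regev and Tang and matching the lower
bound of Khot and Naor. Both results come from a product rule resembling the
rule of Ivanov and Glushkova for lattice colorings. Every lattice is a
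lamination of rescaled stable lattices, the costs of the layers add up, and a
layer of dimension $m$ and scale $d$ costs $O(m/d^2)$. The last estimate, which
has no logarithmic loss, follows from a bound for the Gaussian measure of the
Voronoi cell at all large scales.

\smallskip
\noindent\emph{MSC 2020:} 52C22 (primary); 52C07, 11H31, 46B85, 52A23.\\
\emph{Keywords:} periodic foam, flat torus, Euclidean distortion, lamination,
stable lattice, Voronoi cell, covering radius.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{tile} of a lattice $\Gamma\subset\R^n$ is a measurable set $\Omega$
whose $\Gamma$-translates partition $\R^n$ up to a null set. The boundaries of
these translates form a periodic foam, and Kelvin's problem with prescribed
periods asks for
\[
\sigma(\Gamma)=\inf_\Omega\ \frac{\per\Omega}{\vol\Omega},
\]
where $\per$ is the perimeter in the sense of De Giorgi \cite{Maggi}. Feige,
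Kindler and O'Donnell \cite{FKO} connected $\sigma(\Z^n)$ with parallel
repetition. Kindler, O'Donnell, Rao and Wigderson \cite{KORW} (KORW below)
proved $\sigma(\Z^n)\asymp\sqrt n$, and Alon and Klartag \cite{AK} gave a second
proof. For a lattice with basis matrix $B$, KORW obtained
$\sigma(\Gamma)=O(\|B^{-1}\|_{\mathrm F})$ (Frobenius norm) and showed that this
is sharp for rectangular lattices. In general it is not: for a self-dual
lattice with minimum of order $\sqrt n$ it gives no better than $O(n)$, whereas
the Voronoi cell gives $O(\sqrt n)$. For convex tiles see Naor and Regev
\cite{NR} and the recent work of Novaga and Song \cite{NS}.

The \emph{Euclidean distortion} $c_2(\R^n/\Gamma)$ is the infimum of the numbers
$D$ for which some map $F$ into Hilbert space satisfies
\[
\dist(x-y,\Gamma)\le\|F(x)-F(y)\|\le D\dist(x-y,\Gamma)\qquad(x,y\in\R^n).
\]
Khot and Naor \cite{KN} found lattices with $c_2=\Omega(\sqrt n)$. Haviv and
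Regev \cite{HR} proved $c_2=O(n\sqrt{\log n})$ for all lattices, and Agarwal,
Regev and Tang \cite{ART} improved this to $O(\sqrt{n\log n})$, the best bound
known to us. This paper determines the correct order in both problems. Below,
$\Gamma^*$ is the dual lattice and $\mu$ is the covering radius.

\begin{theorem}[main theorem]\label{thm:main}
There is a universal constant $C$ such that, for every $n$ and every lattice
$\Gamma\subset\R^n$,
\[
\mu(\Gamma^*)\le\sigma(\Gamma)\le C\mu(\Gamma^*),\qquad
c_2(\R^n/\Gamma)\le C\sqrt n .
\]
\end{theorem}

\begin{table}[htbp]\centering\small
\caption{The two upper bounds, and the lower bounds that they match.}
\label{tab:main}
\begin{tabular}{@{}l l l l l@{}}
\toprule
quantity & previous & new & lower bound & where\\
\midrule
$\sigma(\Gamma)$, each $\Gamma$ & $O(\|B^{-1}\|_{\mathrm F})$ \cite{KORW}
 & $O(\mu(\Gamma^*))$ & $\mu(\Gamma^*)$ (Proposition~\ref{prop:floor})
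 & Theorem~\ref{thm:foam}\\
$\sup_\Gamma c_2(\R^n/\Gamma)$ & $O(\sqrt{n\log n})$ \cite{ART}
 & $O(\sqrt n)$ & $\Omega(\sqrt n)$ \cite{KN} & Theorem~\ref{thm:torus}\\
\bottomrule
\end{tabular}
\end{table}

Our method has a parallel in the work of Ivanov and Glushkova \cite{IG} on colorings of
$\R^n$. They build lattices from blocks, by lamination or by orthogonal sums, and
their \emph{product rule} charges a block of width $d_i$ the amount $1/d_i^2$ from
a common budget. We charge a block a Dirichlet energy, which we call the
\emph{cost}. Our rule survives arbitrary shifts between layers, so it applies
to every lattice and produces a budget $\sum_in_i/d_i^2$
(Section~\ref{sec:cost}). The main work is to show that an $n$-dimensional stable
block costs $O(n)$ (Section~\ref{sec:stable}). The estimate of Regev and
Stephens-Davidowitz \cite{RS} would give $O(n\log^2n)$ here; we remove the
logarithms by running their argument at every scale and combining the scales along
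a Brownian path. Section~\ref{sec:floor} shows that no foam can beat the budget,
and Section~\ref{sec:torus} turns the same blocks into an embedding.

\section{Cost and the product rule}\label{sec:cost}

Lattices have full rank in their ambient Euclidean space; sublattices may have
any rank. We write $|x|$ for the Euclidean norm and $V(\Gamma)$ for the Voronoi
cell of the origin. A sublattice $\Gamma'$ with span $W$ is \emph{primitive} if
$\Gamma'=\Gamma\cap W$. In that case $\Gamma/\Gamma'$ denotes the orthogonal
projection of $\Gamma$ to $W^\perp$, and
$\det\Gamma=\det\Gamma'\cdot\det(\Gamma/\Gamma')$. Thus $\Gamma$ is a
\emph{lamination}: a shifted copy of $\Gamma'$ lies over each point of
$\Gamma/\Gamma'$.

Call a compactly supported Lipschitz function $f\ge0$ \emph{admissible} for
$\Gamma$ if $\int f^2=1$ and $f(x)f(x+v)=0$ for all $x$ and all
$v\in\Gamma\setminus\{0\}$. The \emph{cost} of $\Gamma$ is
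\[
\kappa(\Gamma)=\inf\Bigl\{\int|\nabla f|^2:\ f\text{ admissible for }\Gamma\Bigr\},
\qquad\text{so that}\qquad \kappa(d\Gamma)=\kappa(\Gamma)/d^2 .
\]
The next proposition is the construction of \cite{KORW,AK}, written for a general
admissible function.

\begin{proposition}[from cost to foam]\label{prop:foam}
$\sigma(\Gamma)\le4\sqrt{\kappa(\Gamma)}$.
\end{proposition}

\begin{proof}
Let $f$ be admissible and put $h=2\|\nabla f\|_2$, so that $\int|\nabla(f^2)|\le h$.
By the coarea formula, some nonempty level set $U=\{f^2>s\}$, $s>0$, has
$\per U\le h\vol U$. Its open neighborhood $\{f>0\}$ embeds in the torus
$\R^n/\Gamma$.

For a subset $X$ of the torus, let $m(X)$ and $P(X)$ be its volume and perimeter
divided by $\det\Gamma$. For a uniformly random shift $x$,
\begin{equation}\label{eq:shift}
\E\,P\bigl(X\cap(Y+x)\bigr)\le P(X)\,m(Y)+m(X)\,P(Y).
\end{equation}
Indeed, for mollified indicators this follows from the Leibniz rule and Fubini's
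theorem, and it passes to the limit by lower semicontinuity and Fatou's lemma.

Choose $x_1,x_2,\dots$ independently and uniformly in $V(\Gamma)$, and put
\[
\Omega_j=(U+x_j)\setminus\bigcup_{i<j}(U+x_i+\Gamma),\qquad
\Omega=\bigcup_j\Omega_j .
\]
Almost surely finitely many of the open sets $U+x_j$ cover the torus, so $\Omega$
is a bounded tile. Let $p=m(U)$ and $q=1-p$, and let $R_j$ be the part of the torus
missed by the first $j$ translates. Then $\E\,m(R_j)=q^j$, and induction with
\eqref{eq:shift} gives $\E\,P(R_j)\le jq^{j-1}P(U)$. The image of $\Omega_{j+1}$ in
the torus is $R_j\cap(U+x_{j+1})$ and has the same perimeter as $\Omega_{j+1}$. Hence
\[
\E\,\frac{\per\Omega}{\vol\Omega}\le P(U)\sum_{j\ge0}\bigl(jq^{j-1}p+q^j\bigr)
=\frac{2P(U)}p\le2h .\qedhere
\]
\end{proof}

\begin{proposition}[product rule for laminations]\label{prop:product}
If $\Gamma'$ is a proper nonzero primitive sublattice of $\Gamma$, then
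$\kappa(\Gamma)\le\kappa(\Gamma')+\kappa(\Gamma/\Gamma')$.
\end{proposition}

\begin{proof}
Let $f_1$ and $f_2$ be admissible for $\Gamma'$ and $\Gamma/\Gamma'$, and put
$f(x_1,x_2)=f_1(x_1)f_2(x_2)$ on $W\oplus W^\perp$. The product $f(x)f(x+v)$
vanishes because of $f_2$ if $v\in\Gamma\setminus\Gamma'$, and because of $f_1$ if
$v\in\Gamma'\setminus\{0\}$. So $f$ is admissible, and
$\int|\nabla f|^2=\int|\nabla f_1|^2+\int|\nabla f_2|^2$.
\end{proof}

A lattice is \emph{stable} if its determinant is $1$ and all its nonzero
sublattices have determinant at least $1$. In particular its nonzero vectors have
length at least $1$. Every lattice is laminated from rescaled stable ones, by the
following construction of Stuhler and Grayson (see \cite[\S2]{RS}). Put
$\Gamma_0=\{0\}$. Given $\Gamma_{i-1}\ne\Gamma$, choose a nonzero sublattice
$\Gamma_i/\Gamma_{i-1}$ of $\Gamma/\Gamma_{i-1}$ that minimizes
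$\det^{1/\mathrm{rank}}$. The minimum exists because only finitely many
sublattices have determinant below a given bound, and a minimizer is primitive.
Let $n_i$ be its rank, $d_i^{n_i}$ its determinant and $E_i$ its span. We obtain a
flag $\Gamma_1\subset\dots\subset\Gamma_k=\Gamma$ with
\[
\R^n=E_1\oplus\dots\oplus E_k\ \text{ orthogonally},\qquad
\Lambda_i:=d_i^{-1}(\Gamma_i/\Gamma_{i-1})\ \text{ stable},\qquad
d_1\le\dots\le d_k .
\]
The last inequalities follow by comparing $\Gamma_i/\Gamma_{i-1}$ with
$\Gamma_{i+1}/\Gamma_{i-1}$. We fix one such flag for each lattice, write
$W_j=E_1\oplus\dots\oplus E_j$, and define the \emph{budget}
\[
b(\Gamma)=\sum_{i=1}^k\frac{n_i}{d_i^2}.
\]
For a positive definite matrix $A$, let $A|_W$ be the restriction of the form
$\langle Ax,x\rangle$ to the subspace $W$.

\begin{lemma}[trace bound]\label{lem:trace}
If $A$ is positive definite and $\det(A|_{W_j})\,(\det\Gamma_j)^2\ge1$ for all $j$,
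then $\tr A\ge b(\Gamma)$.
\end{lemma}

\begin{proof}
Put $a_i=\tr(A|_{E_i})/n_i$ and $y_i=\log(a_id_i^2)$. Hadamard's inequality and the
inequality of means give $\det(A|_{W_j})\le\prod_{i\le j}a_i^{n_i}$, so
$\sum_{i\le j}n_iy_i\ge0$ for all $j$. The weights $d_i^{-2}$ are positive and
nonincreasing, so Abel summation gives $\sum_in_id_i^{-2}y_i\ge0$. Therefore
$\tr A=\sum_in_id_i^{-2}e^{y_i}\ge\sum_in_id_i^{-2}(1+y_i)\ge b(\Gamma)$.
\end{proof}

\section{The cost of a stable lattice}\label{sec:stable}

Let $\gamma$ be the standard Gaussian measure and $g$ a vector with this law. Let
$N(K,L)$ be the least number of translates of $L$ that cover $K$. In this section
all convex bodies and ellipsoids are symmetric about the origin. We use three
published theorems, in which $C_1$ and $C_2$ are universal constants.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item \emph{Regular ellipsoids} (Pisier \cite[Ch.~7]{Pisier}). For every convex body
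$K\subset\R^n$ there is an ellipsoid $\cE$ such that $N(K,T\cE)\le e^{C_1n/T}$ and
$N(\cE,TK)\le e^{C_1n/T}$ for all $T\ge1$.
\item \emph{The $\ell$-position} (Lewis, Figiel and Tomczak-Jaegermann, Pisier,
combined with Urysohn's inequality \cite[Ch.~1--3]{Pisier}). If a convex body
$L\subset\R^n$ satisfies $\cE\subseteq L\subseteq\Delta\cE$ for some ellipsoid $\cE$,
then $\E\|g\|_{AL}\le C_2\log(1+\Delta)\,(\vol L)^{-1/n}$ for some $A\in\SL_n(\R)$.
\item \emph{The $(B)$-theorem} (Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}).
For a convex body $K$ and a symmetric matrix $H$, the function
$s\mapsto\gamma(e^{sH}K)$ is log-concave.
\end{enumerate}
We also use two standard facts. For convex bodies $K$ and $L$, both $\gamma(x+L)$ and
$\vol(K\cap(x+L))$ are largest at $x=0$ (Anderson's inequality). For every norm,
$(\E\|g\|^8)^{1/8}$ is at most a universal multiple of $\E\|g\|$.

\begin{lemma}[a position for each scale]\label{lem:position}
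There are universal constants $a,t_0\ge1$ with the following property. For every
convex body $K\subset\R^n$ of volume $1$ and every $t\ge t_0$, some $A\in\SL_n(\R)$
satisfies $\gamma(tAK)\ge e^{-an/t^4}$.
\end{lemma}

\begin{proof}
Take $\cE$ from (A), and put $T=t^4$ and $L=(K\cap T\cE)+T^{-1}\cE$. Then
\[
T^{-1}\cE\subseteq L\subseteq2T\cE,\qquad
\vol L\ge\vol(K\cap T\cE)\ge\frac{\vol K}{N(K,T\cE)}\ge e^{-C_1n}.
\]
By (B), some $A\in\SL_n(\R)$ has $\E\|g\|_{AL}\le C_2e^{C_1}\log(1+2t^8)$, a bound that
does not depend on $n$. Markov's inequality for the eighth moment gives
$\PP(\|g\|_{AL}>t/2)=O(t^{-8}\log^8t)$. This is at most $t^{-4}$ once $t$ exceeds a
universal $t_0\ge2$, and then
\[
\gamma\bigl(\tfrac t2AL\bigr)\ge1-t^{-4}\ge e^{-2/t^4}.
\]
Since $L\subseteq K+T^{-1}\cE$, the body $L$ is covered by
$N(\cE,TK)\le e^{C_1n/t^4}$ translates of $2K$. So $\frac t2AL$ is covered by the same
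number of translates of $tAK$, and each has measure at most $\gamma(tAK)$. Hence
$a=C_1+2$ works.
\end{proof}

The position in this lemma depends on $t$. For Voronoi cells of stable lattices, the
variational argument of \cite{RS} removes the need for any change of position.

\begin{proposition}[Gaussian mass of the cell]\label{prop:mass}
If $\Lambda\subset\R^n$ is stable, then $\gamma(tV(\Lambda))\ge e^{-an/t^4}$ for all
$t\ge t_0$.
\end{proposition}

\begin{proof}
Fix $t$ and put $c=t^n(2\pi)^{-n/2}$. The function $\dist(x,\Lambda)$ is periodic, is
at most $|x|$, and equals $|x|$ on $V=V(\Lambda)$. So every tile $\Omega$ of $\Lambda$
satisfies
\begin{equation}\label{eq:best}
\gamma(t\Omega)\le c\int_\Omega e^{-t^2\dist(x,\Lambda)^2/2}\,dx=\gamma(tV).
\end{equation}
Applying this to the tile $AV$ of $A\Lambda$, for $A\in\SL_n(\R)$, gives
\begin{equation}\label{eq:deform}
\gamma\bigl(tV(A\Lambda)\bigr)=c\int_V\max_{v\in\Lambda}e^{-t^2|A(x-v)|^2/2}\,dx ,
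\end{equation}
which is continuous in $A$. The stable lattices form a closed set, which is compact by
Mahler's criterion. We may therefore assume that $\Lambda$ minimizes
$\gamma(tV(\Lambda))$ among them, and we use induction on $n$.

Suppose first that $\Lambda$ has a sublattice $\Lambda'$ of determinant $1$ and rank
strictly between $0$ and $n$. Then $\Lambda'$ is primitive and stable. The quotient
$\Lambda/\Lambda'$ is stable too, since each of its sublattices has the same determinant
as its preimage in $\Lambda$. The product $V(\Lambda')\times V(\Lambda/\Lambda')$ is a
tile of $\Lambda$, so the claim follows from \eqref{eq:best} and the induction hypothesis.

Otherwise (this includes $n=1$), all such sublattices have determinant greater than $1$,
and only finitely many have determinant at most $2$. Hence $A\Lambda$ is stable for all
$A\in\SL_n(\R)$ near the identity. For a symmetric matrix $H$ of trace zero, put
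\[
G(s)=\gamma\bigl(tV(e^{sH}\Lambda)\bigr),\qquad G_0(s)=\gamma\bigl(te^{sH}V\bigr).
\]
The function $G_0$ is given by \eqref{eq:deform} with the maximum replaced by the term
$v=0$. For each interior point $x$ of $V$, the two integrands agree when $|s|$ is small.
Both are Lipschitz in $s\in[-1,1]$ uniformly in $x$, since only finitely many $v$ matter.
By dominated convergence, $G'(0)$ exists and equals $G_0'(0)$. It vanishes because $G$ has
a local minimum at $0$, and (C) then gives $G_0(1)\le G_0(0)$. Every $A\in\SL_n(\R)$ is a
rotation times some $e^H$. Thus $\gamma(tV)\ge\gamma(tAV)$ for all $A\in\SL_n(\R)$, and
Lemma~\ref{lem:position} applies because $\vol V=1$.
\end{proof}

\begin{theorem}[cost is bounded by the budget]\label{thm:cost}
There is a universal constant $C_0$ such that $\kappa(\Lambda)\le C_0n$ for every stable
lattice $\Lambda\subset\R^n$. Consequently $\kappa(\Gamma)\le C_0\,b(\Gamma)$ for every
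lattice $\Gamma$.
\end{theorem}

\begin{proof}
Let $V=V(\Lambda)$. Write standard Brownian motion on $[0,1]$ in the L\'evy--Ciesielski form
\[
\beta_s=sg+\sum_{l\ge0}\ \sum_{j=1}^{2^l}h_{l,j}(s)\,g_{l,j}.
\]
Here $g$ and the $g_{l,j}$ are independent standard Gaussian vectors, and $h_{l,j}$ is the
tent function of height $2^{-l/2-1}$ on the $j$th dyadic interval of length $2^{-l}$.
Consider the event that $g\in t_0V$ and $g_{l,j}\in t_02^{l/3}V$ for all $l,j$. By
Proposition~\ref{prop:mass}, its probability is at least
\[
\exp\Bigl(-an\Bigl(1+\sum_{l\ge0}2^l\,2^{-4l/3}\Bigr)\Bigr)\ge e^{-6an}.
\]
For each $l$ and $s$, at most one $h_{l,j}(s)$ is nonzero. So on this event, for all
$s\in[0,1]$,
\[
\|\beta_s\|_V\le t_0\Bigl(1+\frac12\sum_{l\ge0}2^{-l/6}\Bigr)\le6t_0 .
\]
Let $U$ be the interior of $8t_0V$, and let $\lambda$ be the least Dirichlet eigenvalue of
$-\Delta$ on $U$. On our event, $x+\beta_s$ stays in $U$ for every $x\in V$. The spectral
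theorem for the Dirichlet heat semigroup gives
\[
e^{-\lambda/2}\vol U\ \ge\ \int_U\PP\bigl(x+\beta_s\in U\text{ for all }s\le1\bigr)\,dx
\ \ge\ e^{-6an}\vol V .
\]
Hence $\lambda\le2n(6a+\log(8t_0))$. If $f$ is smooth and compactly supported in the
interior of $V$ and $\int f^2=1$, then $|f|$ is admissible for $\Lambda$. By the variational
principle and scaling, $\kappa(\Lambda)\le(8t_0)^2\lambda\le C_0n$.

For a general lattice, Proposition~\ref{prop:product} gives
$\kappa(\Gamma)\le\sum_i\kappa(\Lambda_i)/d_i^2\le C_0\,b(\Gamma)$.
\end{proof}

\section{An area floor from the dual lattice}\label{sec:floor}

\begin{proposition}[area floor]\label{prop:floor}
$\sigma(\Gamma)\ge\mu(\Gamma^*)$.
\end{proposition}

\begin{proof}
Let $\Omega$ be a tile of finite perimeter and put $\mu=\mu(\Gamma^*)$. By Plancherel's
theorem, $|\widehat{1_\Omega}|^2/\vol\Omega$ is the density of a random vector $\xi$, and
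\begin{equation}\label{eq:char}
\E\,e^{2\pi i\langle\xi,u\rangle}=\frac{\vol(\Omega\cap(\Omega+u))}{\vol\Omega}.
\end{equation}
This vanishes for $u\in\Gamma\setminus\{0\}$, so $\xi$ is uniform modulo $\Gamma^*$. Take a
point $y$ at distance $\mu$ from $\Gamma^*$. The variables $\dist(\xi,\Gamma^*)$ and
$\dist(\xi+y,\Gamma^*)$ have the same law, and their sum is at least $\mu$ (an observation
from \cite{GMR}). Therefore $\PP(|\xi|\ge\mu/2)\ge\frac12$.

Let $\nu$ be the unit normal on the reduced boundary $\partial^*\Omega$. Then
$\vol(\Omega\triangle(\Omega+u))\le\int_{\partial^*\Omega}|\langle u,\nu\rangle|$. Average
this inequality over $u=sg$, with $s>0$, and use \eqref{eq:char}:
\[
s\sqrt{\frac2\pi}\ \frac{\per\Omega}{\vol\Omega}\ \ge\
2\,\E\bigl(1-e^{-2\pi^2s^2|\xi|^2}\bigr)\ \ge\ 1-e^{-\pi^2s^2\mu^2/2}.
\]
The choice $s=\sqrt2/(\pi\mu)$ gives
$\per\Omega/\vol\Omega\ge\frac12\pi^{3/2}(1-e^{-1})\mu>\mu$.
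\end{proof}

A bound of the following type is due to Dadush \cite{Dadush}. We include a short proof.

\begin{lemma}[the budget and the dual lattice]\label{lem:dual}
$b(\Gamma)\le2\pi e\,\mu(\Gamma^*)^2$.
\end{lemma}

\begin{proof}
Let $\xi$ be uniform on $V(\Gamma^*)$, with covariance matrix $\Sigma$. Then
$\tr\Sigma\le\mu(\Gamma^*)^2$, and $\E\,e^{2\pi i\langle\xi,v\rangle}=0$ for
$v\in\Gamma\setminus\{0\}$. So the projection of $\xi$ to $W_j$ is uniform modulo the dual of
$\Gamma_j$ in $W_j$. Its density is therefore at most $\det\Gamma_j$, and its differential
entropy is at least $-\log\det\Gamma_j$. A Gaussian maximizes entropy for a given covariance,
so this entropy is at most $\frac12\log\det(2\pi e\Sigma|_{W_j})$. Now apply
Lemma~\ref{lem:trace} to $A=2\pi e\Sigma$.
\end{proof}

\begin{theorem}\label{thm:foam}
For every lattice $\Gamma$,
\[
\frac{b(\Gamma)}{2\pi e}\ \le\ \mu(\Gamma^*)^2\ \le\ \sigma(\Gamma)^2\ \le\
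16\,\kappa(\Gamma)\ \le\ 16\,C_0\,b(\Gamma).
\]
In particular, $\mu(\Gamma^*)\le\sigma(\Gamma)\le4\sqrt{2\pi eC_0}\ \mu(\Gamma^*)$.
\end{theorem}

\begin{proof}
The four inequalities are Lemma~\ref{lem:dual}, Propositions~\ref{prop:floor}
and~\ref{prop:foam}, and Theorem~\ref{thm:cost}, in this order.
\end{proof}

\begin{corollary}\label{cor:stable}
If $\Gamma\subset\R^n$ is stable or has an integer Gram matrix, then
$\sigma(\Gamma)\le4\sqrt{C_0n}$. If $\Lambda\subset\R^n$ is stable, then
$\mu(\Lambda)\le4\sqrt{C_0n}$.
\end{corollary}

\begin{proof}
Under either hypothesis on $\Gamma$ we have $d_1\ge1$, so $b(\Gamma)\le n$. The dual of a stable
lattice is stable, because $\det(\Lambda^*\cap W^\perp)=\det(\Lambda\cap W)/\det\Lambda$ for every
subspace $W$ spanned by vectors of $\Lambda$. Hence
$\mu(\Lambda)\le\sigma(\Lambda^*)\le4\sqrt{C_0n}$.
\end{proof}

The bound $\mu(\Lambda)=O(\sqrt n)$ is not new. It was derived in \cite{RS} from the slicing
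conjecture, which Klartag and Lehec \cite{KL} have since proved. The argument above does not use
that theorem.

\section{Flat tori: $c_2(\R^n/\Gamma)=O(\sqrt n)$}\label{sec:torus}

The cost controls the energy summed over all directions, but an embedding needs a bound in each
direction separately. We get one by applying Theorem~\ref{thm:cost} to all linear images of a
stable lattice.

\begin{lemma}[a kernel for one block]\label{lem:kernel}
For every stable lattice $\Lambda\subset\R^n$ there is a continuous, compactly supported, positive
definite function $\varphi\ge0$ such that, for all $x$,
\[
\varphi(x)\ge1-C_0|x|^2,\qquad \sum_{v\in\Lambda}\varphi(x+v)\le1 .
\]
\end{lemma}

\begin{proof}
For $f$ admissible for $\Lambda$, put $M(f)=\int\nabla f\,\nabla f^{\mathsf T}$. Let $A$ be
positive definite and let $\Gamma=A^{-1/2}\Lambda$. A linear change of variables shows that
$\inf_f\tr(AM(f))=\kappa(\Gamma)$. For each member $\Gamma_j$ of the flag of $\Gamma$, the lattice
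$A^{1/2}\Gamma_j$ is a sublattice of $\Lambda$. Its squared determinant
$\det(A|_{W_j})(\det\Gamma_j)^2$ is therefore at least $1$. Theorem~\ref{thm:cost} and
Lemma~\ref{lem:trace} give
\begin{equation}\label{eq:minimax}
\inf_f\tr(AM(f))\le C_0\tr A .
\end{equation}

Let $\mathcal C$ be the convex set of symmetric matrices that dominate some convex combination of the
matrices $M(f)$, in the positive semidefinite order. Suppose that $2C_0I\notin\mathcal C$. Then some
symmetric $A\ne0$ satisfies $\tr(AM)\ge2C_0\tr A$ for all $M\in\mathcal C$. This $A$ is positive
semidefinite, because $\mathcal C$ is closed under adding positive semidefinite matrices. Applying
\eqref{eq:minimax} to $A+\varepsilon I$ gives $2\tr A\le\tr A+\varepsilon n$, which is false for small
$\varepsilon$. So some finite convex combination satisfies $\sum_sp_sM(f_s)\preceq2C_0I$. Define
\[
\varphi(x)=\sum_sp_s\int f_s(y)f_s(y+x)\,dy .
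\]
This function is continuous, compactly supported, nonnegative and positive definite, and
\[
1-\varphi(x)=\frac12\sum_sp_s\|f_s(\cdot+x)-f_s\|_2^2
\le\frac12\sum_sp_s\langle M(f_s)x,x\rangle\le C_0|x|^2 .
\]
By admissibility, the periodization $\tilde f_s=\sum_vf_s(\cdot+v)$ has norm $1$ in
$L^2(\R^n/\Lambda)$. Hence
$\sum_v\varphi(x+v)=\sum_sp_s\langle\tilde f_s,\tilde f_s(\cdot+x)\rangle\le1$.
\end{proof}

\begin{theorem}\label{thm:torus}
For every lattice $\Gamma\subset\R^n$,
\[
c_2(\R^n/\Gamma)^2\le\tfrac43(C_0+1)(8+512\,C_0n).
\]
\end{theorem}

\begin{proof}
Use the flag of $\Gamma$, and write $x=\sum_ix_i$ with $x_i\in E_i$. Let $\varphi_i$ be the kernel of
the stable block $\Lambda_i$; note that $0\le\varphi_i\le1$ and $\varphi_i(0)=1$. Below, $r$ and $r'$
range over the powers $2^j$, $j\in\Z$. Put
\[
J_r=\{i:d_i\ge r\},\qquad D_rx=\sum_{i\in J_r}\frac{x_i}{d_i},\qquad
\rho_r(x)=\dist(D_rx,D_r\Gamma).
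\]
The lattice $D_r\Gamma$ is laminated from the blocks $\Lambda_i$, $i\in J_r$. The last nonzero component
of any nonzero vector of $D_r\Gamma$ lies in one of these blocks, so such a vector has length at least $1$.

\emph{The map.} For $y$ in the span of $D_r\Gamma$, define
\[
\Phi_r(y)=\sum_{v\in D_r\Gamma}e^{-|y+v|^2}\prod_{i\in J_r}\varphi_i(y_i+v_i),
\]
with $\Phi_r=1$ if $J_r$ is empty. Summing one block at a time, starting with the lowest, gives
$\sum_v\prod_i\varphi_i(y_i+v_i)\le1$. This bounds $\Phi_r$ from above, and the term $v=0$ bounds it from
below:
\begin{equation}\label{eq:Phi}
1-(C_0+1)|D_rx|^2\ \le\ \Phi_r(D_rx)\ \le\ e^{-\rho_r(x)^2}.
\end{equation}
The function $\Phi_r$ is the periodization of a continuous, compactly supported, positive definite function.
So its Fourier coefficients $c_{r,\xi}$, $\xi\in(D_r\Gamma)^*$, are nonnegative and sum to $\Phi_r(0)=1$.
Hence
\[
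F(x)=\Bigl(r\sqrt{c_{r,\xi}/2}\ e^{2\pi i\langle\xi,D_rx\rangle}\Bigr)_{r\le d_k,\ \xi}
\]
is a $\Gamma$-periodic map into Hilbert space, and $\|F(x)-F(y)\|^2=\psi(x-y)$, where
\[
\psi(x)=\sum_rr^2\bigl(1-\Phi_r(D_rx)\bigr).
\]

\emph{Upper bound.} By \eqref{eq:Phi},
\[
\psi(x)\le(C_0+1)\sum_i\frac{|x_i|^2}{d_i^2}\sum_{r\le d_i}r^2\le\tfrac43(C_0+1)|x|^2 .
\]
Since $\psi$ is periodic, we may replace $|x|$ by $\dist(x,\Gamma)$ on the right.

\emph{Lower bound.} As $1-e^{-u}\ge\frac12\min(1,u)$ for $u\ge0$, \eqref{eq:Phi} gives
\begin{equation}\label{eq:lower}
2\psi(x)\ge\sum_rr^2\min\bigl(1,\rho_r(x)^2\bigr).
\end{equation}
Fix a power of two $r_0\le d_1$, and let $r\ge r_0$ be the least power of two with $\rho_r(x)<\frac12$. It
exists because $\rho_r=0$ for $r>d_k$. After subtracting a vector of $\Gamma$ from $x$, we may assume that
$|D_rx|<\frac12$. For $r'\ge r$ we then have $|D_{r'}x|<\frac12$, so the origin is the point of $D_{r'}\Gamma$
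nearest to $D_{r'}x$, and $\rho_{r'}(x)=|D_{r'}x|$. For $i\in J_r$, the largest $r'\le d_i$ satisfies $r'\ge r$
and $r'>d_i/2$. Thus \eqref{eq:lower} gives
\[
\sum_{i\in J_r}|x_i|^2\le8\psi(x).
\]
If $r=r_0$, this sum includes every block and we are done. Otherwise $\rho_{r/2}(x)\ge\frac12$, and
\eqref{eq:lower} gives $r^2\le32\psi(x)$. Go through the indices $i\notin J_r$ in decreasing order, and at
each one subtract a vector of $\Gamma_i$ so that $|x_i|\le d_i\,\mu(\Lambda_i)$. Such a step does not change the
components of higher index. By Corollary~\ref{cor:stable}, $d_i\,\mu(\Lambda_i)\le4r\sqrt{C_0n_i}$. Therefore
\[
\dist(x,\Gamma)^2\le8\psi(x)+16\,C_0nr^2\le(8+512\,C_0n)\,\psi(x).
\]
The two bounds on $\psi$ prove the theorem.
\end{proof}

Theorems~\ref{thm:foam} and~\ref{thm:torus} together give Theorem~\ref{thm:main}.

\section{Scope and provenance}\label{sec:scope}

No step of the proofs relies on a computer. The constant $C_0$ depends on the constants in (A) and (B), and we
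have not optimized it. The tiles of Proposition~\ref{prop:foam} are bounded but need not be convex or connected.
We do not know whether convex tiles attain $O(\mu(\Gamma^*))$ for every lattice.

\paragraph{Contributions and the use of AI.}
The scheme of laminated blocks with additive inverse-square costs has a parallel in
\cite[\S3.3 and Proposition~4.6]{IG}; the Eisenstein identity of that paper is not needed here.
Proposition~\ref{prop:foam} follows \cite{KORW,AK}. The proof of Proposition~\ref{prop:mass} is the argument of
\cite{RS}, which builds on ideas of Bobkov and of Shapira and Weiss, with Lemma~\ref{lem:position} as a new input.
The truncation in that lemma is a step of Milman's isomorphic symmetrization, and the dyadic expansion in
Theorem~\ref{thm:cost} is a standard small-ball technique. Embeddings assembled from periodized kernels along a flag
of sublattices appear in \cite{HR,ART}. To our knowledge, the logarithm-free cost bound, the comparison of
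$\sigma(\Gamma)$ with $\mu(\Gamma^*)$ up to constants, and the distortion bound are new. The arguments and the text
were produced by an AI language model.

\end{document}
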